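\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbh}{\mathbb H}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dg}{^{\circ}}

\begin{document}

\title[Constant Sections with Two Centers]{Constant Sections with Two Centers: The Equichordal Problem in Dimensions up to Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52A20; Secondary 44A12, 37C29}

\begin{abstract}
An interior point of a convex body is called $k$-equisectional if all $k$-dimensional sections through it have the same volume. By Rychlik's solution of the equichordal problem, two such points cannot exist when $k=1$. We prove that they cannot exist when $k=3$ or when $k$ is a power of two. This settles the problem for sections of every dimension in $\bbr^n$, $n\le5$, and for hyperplane sections in $\bbr^9,\bbr^{17},\bbr^{33},\dots$. No smoothness is assumed, and the distance between the points is arbitrary. The proofs rest on the complex dynamics of the two reflections attached to the centers.
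\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\bbr^n$, and let $\varrho_p$ be its radial function with respect to an interior point $p$. If $\xi$ is a $k$-dimensional linear subspace, $1\le k\le n-1$, then
\begin{equation}\label{vol}
\operatorname{vol}_k\big(K\cap(p+\xi)\big)=\frac1k\int_{\mathbb S^{n-1}\cap\,\xi}\varrho_p^k(u)\,d\sigma(u),
\end{equation}
which is the Funk transform of $\varrho_p^k/k$. We call $p$ a {\it $k$-equisectional point} if (\ref{vol}) does not depend on $\xi$. Bodies with one such point abound: it suffices to add a small smooth odd function to $\varrho_p^k\equiv1$. The question is whether a body can have two of them.

For $k=1$ this is the equichordal problem of Fujiwara \cite{Fu} and Blaschke, Rothe, and Weitzenb\"ock \cite{BRW}; see \cite[Problem A1]{CFG}. Wirsing \cite{W} showed that the boundary of a planar solution must be analytic. Sch\"afke and Volkmer \cite{SV} excluded centers that are very close to each other, and Rychlik \cite{Ry} gave the negative answer in full.

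For $k\ge2$ one is led to Gardner's generalization of the problem, in which the two parts of a chord are raised to the power $k$ before they are added; see \cite{G87} and \cite[Chapter 6]{G}. The answer depends on the exponent. The foci of an ellipse solve the problem with exponent $-1$ (cf.\ \cite{Fa}), and any two points of a disc solve its limiting version with exponent $0$. Uniqueness of analytic solutions of such problems was studied by Prieto-Mart\'{\i}nez \cite{PM}. We know of no published answer to the existence question for any $k\ge2$.

We show that the answer is negative for $k=3$ and for $k=2,4,8,16,\dots$. This completes the picture in dimensions $n\le5$. Other values of $k$, the first of which is $k=5$, are not settled here; see Remark \ref{limits}.

Our starting point is the treatment of Funk transforms with two centers by Agranovsky and Rubin \cite{AR}. They convert the data at each center into a functional equation for the reflection along the chords through that center. They then iterate the product of the two reflections, which is attracted to an endpoint of the common chord. In our setting the reflections depend on the unknown body, and the iteration produces the stable curve of a nonlinear map. The body exists only if this curve coincides with its mirror image.

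Following Rychlik, we look for the obstruction in the complex domain. For entire maps such coincidences are ruled out by a theorem of Ushiki \cite{U}, but our map is multivalued. We overcome this difficulty in two ways. If $k$ is a power of two, a parity argument in the ring of cyclotomic integers shows that orbits passing near a singular point are trapped for a long time, whatever branches are chosen. A maximum over all branches then gives subharmonic functions that grow too fast. If $k=3$, we continue one branch to a half-plane, using the description of subordination functions as Denjoy--Wolff points, which is borrowed from free probability \cite{BB}.

\vskip 0.2 truecm

\noindent{\bf Plan of the Paper.} In Section 2 we reduce the problem to a recurrence. Section 3 is devoted to its singular orbits, and Section 4 to the case when $k$ is a power of two. The case $k=3$ is treated in Section 5. It depends on Lemma \ref{key}, which is proved in Section 6.

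The main results are Theorems \ref{main2} and \ref{main3} and Corollary \ref{five}.

\section{Preliminaries}

\subsection{Notation}
We write $\bbh=\{a\in\mathbb C:\Re a>0\}$ and $f(a)=(1+a^2)^{-k/2}$, where $k\ge2$ is an integer. Convexity will not be needed. By a {\it body with two $k$-equisectional points} we mean a compact set in $\bbr^n$, $n>k$, which is star-shaped about two distinct points $p_1,p_2$, has a positive continuous radial function about each of them, and for which (\ref{vol}) is constant for $p=p_1$ and for $p=p_2$. The two constants may differ. In this section we suppose that such a body exists.

\subsection{Reduction to the Plane}
The Funk transform is injective on even continuous functions \cite{H}. Hence
\begin{equation}\label{chord}
\varrho_{p_\iota}^k(u)+\varrho_{p_\iota}^k(-u)=c_\iota,\qquad \iota=1,2.
\end{equation}
Let $K$ now denote the section of the body by a $2$-plane through $p_1$ and $p_2$. The line $p_1p_2$ will be called the axis, and $\ell=|p_1-p_2|$.

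\begin{lemma}\label{norm}
After a dilation, $c_1=c_2=1$, and each endpoint of the chord on the axis lies at distance $b$ from the nearer center, where $b^k+(b+\ell)^k=1$.
\end{lemma}
\begin{proof}
We use a standard measure from \cite[Chapter 6]{G}. If $y$ is the distance to the axis, then polar coordinates about $p_\iota$ give $\int_Ky^{k-2}=(c_\iota/k)\int_0^\pi\sin^{k-2}\theta\,d\theta$. Thus $c_1=c_2$. If $b_1,b_2$ are the two distances in question, then $b_1^k+(b_2+\ell)^k=b_2^k+(b_1+\ell)^k$. Since $(t+\ell)^k-t^k$ is strictly increasing, $b_1=b_2$.
\end{proof}

\subsection{The Two Reflections}
Choose a point $P_0\in\partial K$ off the axis and a center $q_0\in\{p_1,p_2\}$. Let $q_j$, $j\in\mathbb Z$, run alternately through the two centers. Define $P_j\in\partial K$ by requiring that $[P_{j-1},P_j]$ be a chord through $q_j$. Let $y_j>0$ be the distance from $P_j$ to the axis, and let $a_j$ be the cotangent of the angle between $P_j-q_j$ and $q_j-q_{j+1}$.

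The projection of $P_j-q_{j+1}$ onto the direction of $q_j-q_{j+1}$ is $a_jy_j+\ell$. Together with (\ref{chord}), this gives
\begin{equation}\label{rec}
a_{j+1}=a_j+\frac{\ell}{y_j},\qquad y_j^k+y_{j+1}^k=f(a_{j+1}).
\end{equation}
A sequence $X_j=(a_j,y_j)$ satisfying (\ref{rec}) is called an {\it orbit}, and those just constructed are {\it boundary orbits}. An orbit with positive $y_j$ is determined by any one of its terms. We set
\[(a,y)^*=(-a-\ell/y,\;y).\]
If $(X_j)$ is an orbit, then so is $(X_{-j-1}^*)$. For a boundary orbit this reversal amounts to starting from $P_{-1}$ instead of $P_0$.

There are four {\it types} of boundary orbits, according to the choice of $q_0$ and of the side of the axis containing $P_0$. For each type, $a_0$ ranges over $\bbr$, the value $y_0$ is a continuous function of $a_0$, and
\begin{equation}\label{lim}
a_0y_0\to b\quad\text{as}\quad a_0\to+\infty
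\end{equation}
by Lemma \ref{norm}. Also $a_j\to\pm\infty$ as $j\to\pm\infty$, because $y_j\le1$.

\subsection{The Stable Curve}
In the coordinates $u=1/a$, $x=ay$, one step of (\ref{rec}) reads
\[u'=\frac{ux}{x+\ell},\qquad x'=\big((1+u'^2)^{-k/2}-(x+\ell)^k\big)^{1/k}.\]
This map is holomorphic near its fixed point $(0,b)$. The eigenvalues there are $1/\lambda$ and $-\lambda^{k-1}$, where $\lambda=(b+\ell)/b>1$. By the stable manifold theorem, the points whose forward orbits stay near $(0,b)$ form a holomorphic graph over the $u$-axis. We call it the {\it stable curve}.

The map is real and commutes with $u\mapsto-u$. Hence Koenigs' linearization gives a parametrization
\[S(\zeta)=(A(\zeta),Y(\zeta))\]
of the stable curve, for which $S(\zeta/\lambda^j)$, $j\ge0$, is an orbit. The functions $A,Y$ are odd and real on $\bbr$, $A$ has a simple pole at $0$ with positive residue, and $AY\to b$ as $\zeta\to0$. We scale $\zeta$ so that, on a punctured neighborhood of the closed unit disc, $S$ is a holomorphic immersion, $|A|>1$, and $Y\ne0$. By (\ref{lim}), every term of a boundary orbit with sufficiently large $a_j$ lies on the stable curve.

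\begin{lemma}\label{sym}
Let $y$ be a positive function on an interval $(-\varepsilon,\infty)$, $\varepsilon>0$, and let $\psi(a)=a+\ell/y(a)$. Suppose that $y(a)^k+y(\psi(a))^k=f(\psi(a))$ and that $ay(a)\to b$ as $a\to\infty$. Then
\begin{equation}\label{symm}
y(a)^k+y(-a)^k=f(a),\qquad |a|<\varepsilon.
\end{equation}
\end{lemma}
\begin{proof}
The forward orbit of $(a,y(a))$ converges to the fixed point. For large $j$, its $j$th term therefore lies on the stable curve and coincides with the $j$th term of a boundary orbit of any prescribed type. Going backward, we see that $y_0=y(a_0)$ for every boundary orbit with $a_0>-\varepsilon$. For the reversed orbit this reads $y_{-1}=y(-a_0)$, $a_0<\varepsilon$. It remains to use (\ref{rec}).
\end{proof}

\section{Singular Orbits}

In Sections 3 and 4, $k\ge2$ is a power of two. Then $f$ is rational, and we consider complex orbits $X_0,\dots,X_N$. It is understood that $y_j\ne0$, and that $a_j\ne\pm i$ for $j\ge1$. Any $k$th root may be chosen at each step.

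\subsection{Continuation to a Singular Point}

\begin{lemma}\label{domain}
There are a bounded Jordan domain $U$, containing the unit disc, and a point $\zeta_0\in U$ with the following properties. The map $S$ extends to a holomorphic immersion of a neighborhood of $\overline U$, punctured at $0$. For $\zeta\in U\setminus\{0\}$, the sequence $S(\zeta/\lambda^j)$, $j\ge0$, is an orbit. Finally, $A(\zeta_0)=i$.
\end{lemma}
\begin{proof}
For small $\xi>0$ we have $S(-i\xi)=(is,-ih)$ with $s>1$ and $h>0$. In these variables (\ref{rec}) becomes
\[s_{j+1}=s_j+\ell/h_j,\qquad h_j^k+h_{j+1}^k=(s_{j+1}^2-1)^{-k/2}.\]
If $s_j>1$ and $h_j,h_{j+1}>0$, then $h_j^k<(s_{j+1}^2-1)^{-k/2}<(s_j^2-1)^{-k/2}$. Hence there is a predecessor with $h_{j-1}>0$. It is given by a locally biholomorphic map, and $s_{j-1}<s_j-\ell(s_j^2-1)^{1/2}$.

Consequently, if $s>1$ for $0<\xi\le\xi_1$, then $S(-i\xi)$ continues analytically to $\xi\le\lambda\xi_1$. By the last inequality, $s$ cannot stay above $1$ forever. Let $\xi_0$ be the first point where $s=1$, and put $\zeta_0=-i\xi_0$. We take for $U$ the union of the unit disc and a thin neighborhood of the segment $[0,\zeta_0]$.
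\end{proof}

\subsection{The Trap}

\begin{lemma}\label{trap}
For every $B>0$ there is $C>0$ with the following property. If $X_0,\dots,X_N$, $N\ge1$, is an orbit with $|y_0|\le B$, and $a_1$ lies within $(2N)^{-C}$ of $i$ or $-i$, then $|y_N|>B$.
\end{lemma}
\begin{proof}
By complex conjugation we may assume that $a_1$ is close to $i$. Put
\[u_j=a_j-i,\qquad W_j=(-1)^{j-1}y_j^k,\qquad t=|u_1|,\qquad F=f(a_1).\]
Then $|F|\asymp t^{-k/2}$, and
\begin{equation}\label{W}
W_j=W_{j-1}+(-1)^{j-1}f(a_j),\qquad f(a_j)=(2iu_j+u_j^2)^{-k/2}.
\end{equation}
We write $O^*(x)$ for a quantity bounded by $(2N)^{C'}x$, with $C'$ depending only on $k,\ell,B$. Finitely many such exponents occur, and $C$ is chosen much larger than all of them. Call an odd index $m$ {\it good} if
\[(2N)^{-1}\le|u_m/u_1|\le2,\qquad 1/2\le|W_m/F|\le2N^2.\]
The index $1$ is good.

STEP I. We follow the orbit from a good index $m$ until it returns to the singular point. Put $d=\ell/y_m$, so that $|d|=O(t^{1/2})$ and $1/d=O^*(t^{-1/2})$. As long as $W_j/W_m$ is close to $1$, we have
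\[\ell/y_j=d\,e_j\,(W_j/W_m)^{-1/k},\qquad e_j^{2k}=1,\]
with the principal root. Let $z_j=e_m+\dots+e_{j-1}$, and let $m'>m$ be the first index with $z_{m'}=0$, if there is one.

The number $z_j$ is an algebraic integer of degree at most $k$, and its conjugates have modulus at most $N$. Hence $|z_j|\ge N^{-k}$ unless $z_j=0$. We claim that
\begin{equation}\label{exc}
\begin{aligned}
W_j&=W_m\big(1+O^*(t^{k/4})\big),&& m\le j<m',\\
u_j&=u_m+d\,\big(z_j+O^*(t^{k/4})\big),&& m\le j\le m',
\end{aligned}
\end{equation}
and that these relations hold up to $j=N$ if $m'$ does not exist.

Indeed, suppose that $\frac12|dz_l|\le|u_l|\le1$ for $m<l\le j$. Then $\sum_{m<l\le j}|f(a_l)|=O^*(t^{-k/4})$. By (\ref{W}), this gives the first relation up to $j$, and hence the second up to $j+1$. Since $|u_m|\le2t$, the second relation restores our supposition for $l=j+1$, provided $z_{j+1}\ne0$. The claim follows by induction.

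STEP II. {\it The index $m'$ is odd.} Since $k$ is a power of two, the minimal polynomial of $e^{\pi i/k}$ is $x^k+1$. Hence $e^{\pi i/k}\mapsto1$ defines a ring homomorphism $\mathbb Z[e^{\pi i/k}]\to\mathbb Z/2\mathbb Z$. It sends $z_{m'}=0$ to $m'-m$, which is therefore even.

STEP III. We compute the effect of one return. If $k\ge4$, then (\ref{exc}) gives $u_{m'}=u_m+O^*(t^{3/2})$.

If $k=2$, we expand $(W_j/W_m)^{-1/2}$ to the first order and sum by parts. This yields
\[u_{m'}=u_m+\frac{d}{2W_m}\sum_{m<j<m'}(-1)^{j-1}f(a_j)\,z_j+O^*(t^{3/2}).\]
Here $2i\,dz_jf(a_j)=1+O^*(t^{1/2})$, and the signs add up to $-1$. Thus $u_{m'}=u_m-1/(4iW_m)+O^*(t^{3/2})$.

Put $x=u_m/u_1$, $M=W_m/F$, and let $x',M'$ be the same ratios at $m'$. By Step II, the term $f(a_{m'})$ enters (\ref{W}) with the plus sign. Up to errors $O^*(t^{1/2})$, as long as $|x'|\ge(2N)^{-1}$, we obtain
\[x'=\begin{cases}x,&k\ge4,\\ x-1/(2M),&k=2,\end{cases}\qquad\quad M'=M+(x')^{-k/2}.\]
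Without the errors, the solution starting at $(1,1)$ has the $\nu$th term $(1,\nu)$ if $k\ge4$, and $(1/\nu,\;\nu(\nu+1)/2)$ if $k=2$.

Let $\epsilon_\nu$ be the larger of the two relative deviations from this solution. While $\epsilon_\nu$ is small, the recurrence gives $\epsilon_{\nu+1}\le(1+c/\nu)\,\epsilon_\nu+O^*(t^{1/2})$ with $c=c(k)$. Since $\prod_{\nu\le N}(1+c/\nu)=O^*(1)$, we get $\epsilon_\nu=O^*(t^{1/2})$. So all successive return indices are good. By (\ref{exc}), $|y_N|^k=|W_N|\ge|F|/4>B^k$.
\end{proof}

\section{Sections Whose Dimension Is a Power of Two}

\begin{definition}
A {\it connection} of length $N$ from $z\in U\setminus\{0\}$ to $\zeta\in U\setminus\{0\}$ is an orbit $X_0,\dots,X_N$ with $X_0=S(z)^*$ and $X_N=S(\zeta)$. It is {\it persistent} if it belongs to a family of connections in which $z$ and all $X_j$ are holomorphic functions of $\zeta$ on an open set.
\end{definition}

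Let $G$ be the Green function of $U$ with pole at $\zeta_0$, extended by zero outside $U$. It is continuous and subharmonic on $\mathbb C\setminus\{\zeta_0\}$. For $\zeta\in U$, let $V_N(\zeta)$ be the supremum of $G(z)$ over all persistent connections of length $N$ from some $z$ to $\zeta$. If there are none, we put $V_N(\zeta)=0$. Extension by zero is the device used in the proof of Rad\'o's theorem.

\begin{lemma}\label{sub}
There is $C>0$ such that, for every $N\ge1$,

{\rm (i)} $V_N=0$ on the disc $|\zeta-\zeta_0|\le(2N)^{-C}$, and $V_N\le 2C\log 2N$ on $U$;

{\rm (ii)} $V_N$ is subharmonic on $U$ outside a finite set.
\end{lemma}
\begin{proof}
(i) For a connection we have $a_1=-A(z)$ and $|y_0|,|y_N|\le B=\sup_U|Y|$. By Lemma \ref{trap}, $|z-\zeta_0|>(2N)^{-C}$ if $C$ is large enough. This bounds $G(z)$. Reversal of the orbit interchanges $z$ and $\zeta$, so also $|\zeta-\zeta_0|>(2N)^{-C}$.

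(ii) A backward step in (\ref{rec}) consists of rational operations and the extraction of one root. Thus $N$ backward steps from $S(\zeta)$ produce finitely many algebroid functions near $\overline U$. We discard the branches on which some $y_j\equiv0$, or some $a_j\equiv\pm i$ with $j\ge1$. Near any point $\zeta_1$ outside a finite set, all orbits ending at $S(\zeta)$ are then given by finitely many holomorphic branches.

Fix one branch, with initial term $X_0(\zeta)$. The equation $S(z)^*=X_0(\zeta_1)$ has finitely many solutions $z_1\in\overline U$. By compactness, the solutions for nearby $\zeta$ are close to these. Near $z_1$, the map $z\mapsto S(z)^*$ parametrizes a smooth curve $\{\Phi=0\}$.

If $\Phi(X_0(\zeta))\not\equiv0$, then $z_1$ gives rise to no persistent connections near $\zeta_1$. Otherwise $X_0(\zeta)=S(z(\zeta))^*$ with a holomorphic function $z(\zeta)$, which omits $\zeta_0$ by the proof of (i). Thus, near $\zeta_1$, the function $V_N$ is the maximum of zero and finitely many subharmonic functions $G(z(\zeta))$.
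\end{proof}

\begin{theorem}\label{main2}
If $k\ge2$ is a power of two, there is no body with two $k$-equisectional points.
\end{theorem}
\begin{proof}
Suppose that such a body exists, and put $M_N=\sup_{|\zeta|<1/2}V_N(\zeta)$.

Consider the boundary orbits of one type with $0\le a_0\le1$. For a fixed large $j$, we have $X_j=S(\zeta)$ and $X_{-j}=S(z)^*$ with $|z|,|\zeta|<1/2$. Here $z$ and $\zeta$ are continuous injective functions of $a_0$. The positive backward branch is holomorphic near these points. For this branch, the function $\Phi(X_0(\zeta))$ from the preceding proof has non-isolated zeros. So these connections are persistent, and $M_{N_0}>0$ for $N_0=2j$.

Fix $J$ such that $\lambda^{-J}U\subset\{|\zeta|<1/2\}$. A persistent connection to $\zeta\in U$ can be prolonged by $J$ steps along the stable curve, and this does not change $z$. Hence
\[V_N\le M_{N+J}\quad\text{on}\quad U.\]
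Let $G_N$ be the maximum of $G$ on the circle $|\zeta-\zeta_0|=(2N)^{-C}$; then $G_N=O(\log2N)$. We apply the maximum principle in the part of $U$ outside this circle. By Lemma \ref{sub},
\[V_N\le M_{N+J}\,(1-G/G_N)\]
there. The finite exceptional set causes no difficulty, because $V_N$ is bounded and, by its definition, lower semicontinuous.

Since $G$ has a positive lower bound on $\{|\zeta|\le1/2\}$, we conclude that
\[M_{N+J}\ge\Big(1+\frac{c}{\log2N}\Big)M_N\]
with $c>0$ independent of $N$. Therefore $M_{N_0+mJ}\ge M_{N_0}\exp(c'm/\log m)$ for large $m$, with $c'>0$. This contradicts the bound $M_N\le2C\log2N$.
\end{proof}

\begin{remark}\label{limits}
If $k$ has an odd prime factor, an odd number of $2k$th roots of unity can add up to zero. If $k$ is odd, then, in addition, $f$ is two-valued. In either case the large terms in (\ref{W}) may cancel, and the proof of Lemma \ref{trap} breaks down.
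\end{remark}

\section{Three-Dimensional Sections}

From now on $k=3$. Let $\Omega$ be the Riemann sphere without the segment $[-i,i]$, and let $R(a)=\sqrt{1+a^2}$ be the branch on $\Omega$ with $R(a)\sim a$ at infinity. Even holomorphic functions on $\Omega$ are the same as holomorphic functions of the variable $v=a/R(a)\in\bbh$.

The unknowns will be the lengths $r=R(a_j)y_{j-1}$ and $\rho=R(a_j)y_j$ of the two parts of a chord. Let $\mathcal R$ be the set of even holomorphic functions $r$ on $\Omega$ which are real on $\bbr$ and satisfy
\[r(\infty)=b+\ell,\qquad|\arg r|\le\pi/3.\]
This set is convex and compact in the topology of locally uniform convergence.

\subsection{Subordination}
We recall that every holomorphic map $\phi:\bbh\to\bbh$, other than the identity, has a {\it Denjoy--Wolff point}. This is the unique fixed point of $\phi$ in $\bbh$, if there is one. Otherwise it is the unique point of $i\bbr\cup\{\infty\}$ whose horodiscs are mapped by $\phi$ into themselves. By a theorem of Heins \cite{He} (see also \cite[Theorem 1.1]{BBH}), if a sequence of such maps converges pointwise to such a map, then their Denjoy--Wolff points converge to that of the limit.

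Given $r\in\mathcal R$, put $D=\ell R/r$. The maximum principle in the first quadrant of the $v$-plane gives $|\arg r|\le|\arg v|$. If $a$ lies in the first quadrant, then so do $v$ and $R=a/v$, whence $-\arg v\le\arg D\le\arg a$. Thus $D(\bbh)\subset\bbh$. Moreover, $D(a)\sim\gamma a$ at infinity, where $\gamma=\ell/(b+\ell)<1$.

For $\Re a\ge0$, let $\psi(a)$ be the Denjoy--Wolff point of the map $w\mapsto a+D(w)$. It is finite because $\gamma<1$. It lies in $\bbh$ if $a\in\bbh$. Whenever $\psi(a)\in\bbh$, we have
\begin{equation}\label{psi}
\psi(a)=a+D(\psi(a))
\end{equation}
and $|D'(\psi(a))|<1$. Near such a point $a$, the function $\psi$ extends holomorphically as a solution of (\ref{psi}). We set
\[y(a)=\frac{\ell}{\psi(a)-a},\qquad\rho(a)=R(a)\,y(a),\]
where $R\ge0$ on $[-i,i]$. Note that $\Re y\ge0$.

\begin{lemma}\label{rho}
The function $y$ is finite and continuous on $[-i,i]$. The function $\rho$ is continuous on $\overline\bbh$ and extends to an even holomorphic function on $\Omega$, real on $\bbr$, with $\rho(\infty)=b$. The map $r\mapsto\rho$ is continuous from $\mathcal R$ to the $\sup$-norm.
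\end{lemma}
\begin{proof}
Suppose that $\psi(a)=a$ for some $a\in[-i,i]$. Invariance of horodiscs gives $\Re(1/D(a+t))\ge1/t$ for $t>0$, so that $|r(a+t)|\ge\ell|R(a+t)|/t$. The right side has order $t^{-1}$ if $a\ne\pm i$, and $t^{-1/2}$ if $a=\pm i$. On the other hand, $\Re r^{3/2}\ge0$ implies $|r|^{3/2}\le c\,(1+|v|^2)/\Re v$. At $a+t$ this bound is $O(t^{-1})$ and $O(t^{-1/2})$, respectively, a contradiction. Hence $\psi(a)\ne a$. By Heins' theorem, $y(a)$ is jointly continuous in $(r,a)$ for $a\in\bbh\cup[-i,i]$.

Next, $\chi(w)=-iD(iw)$ is a Pick function, real outside $[-1,1]$ and positive on $(1,\infty)$. By its Nevanlinna representation, it is concave on $(1,\infty)$. Thus $g(w)=w-\chi(w)$ is convex there, $g(w)<w$, and $g(w)\to\infty$ as $w\to\infty$. For each $s>1$ there is therefore $w>s$ with $g(w)=s$ and $g'(w)>0$.

The local inverse of $\mathrm{id}-D$ sending $is$ to $iw$ maps nearby points of $\bbh$ into $\bbh$. By uniqueness of the fixed point, it coincides with $\psi$. The same holds for $s<-1$ and at infinity, where $\psi(a)\sim a/(1-\gamma)$. Thus $\psi-\mathrm{id}$ is analytic, nonzero, and purely imaginary on $i\bbr\setminus[-i,i]$. The reflection principle gives the required extension of $\rho$, and $\rho(\infty)=\ell(1-\gamma)/\gamma=b$. The last statement follows from the joint continuity and the maximum principle.
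\end{proof}

\subsection{Continuation of the Stable Curve}
The following a priori estimate is proved in Section \ref{proofkey}.

\begin{lemma}\label{key}
Let $r\in\mathcal R$ satisfy $r^3+\tau\rho^3=c$, where $0<\tau\le1$ and $c>0$. Then there is no point $a_0\in[-i,i]$ with $\tau\rho(a_0)^3\in[c,\infty)$.
\end{lemma}

\begin{lemma}\label{exist}
There is $r\in\mathcal R$ such that $r^3+\rho^3=1$.
\end{lemma}
\begin{proof}
Fix $L>0$. For $r\in\mathcal R$, put
\[M=\sup_\Omega\big(\Re\rho^3-L|\Im\rho^3|-b^3\big)\ge0,\qquad\tau=\min\{1,\;(b+\ell)^3/M\},\]
\[T=(b+\ell)^3+\tau\,(b^3-\rho^3).\]
Then $\Re T+L|\Im T|\ge0$ on $\Omega$. By the open mapping theorem, the inequality is strict, so $T$ omits $(-\infty,0]$. The principal root $T^{1/3}$ therefore belongs to $\mathcal R$. By Lemma \ref{rho} and the Schauder--Tychonoff theorem, the map $r\mapsto T^{1/3}$ has a fixed point $r_L$. If $\tau=1$ for this point, we are done.

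Suppose that $\tau<1$ for every $L$. Then $\Re T=-L|\Im T|$ at some point $a_L\in[-i,i]$. Let $L\to\infty$ along a sequence for which $r_L$, $\tau$, and $a_L$ converge. By Lemma \ref{rho}, the functions $\rho$ converge uniformly. In the limit, $r^3+\tau\rho^3=c$ with $c=(b+\ell)^3+\tau b^3$, and $\tau\rho(a_0)^3\in[c,\infty)$ at some $a_0\in[-i,i]$. In particular, $\tau>0$. This contradicts Lemma \ref{key}.
\end{proof}

\begin{theorem}\label{main3}
There is no body with two $3$-equisectional points.
\end{theorem}
\begin{proof}
Suppose that such a body exists, and take $r$ from Lemma \ref{exist}. The point $\psi(0)$ is real by symmetry and nonzero by Lemma \ref{rho}, so $\psi(0)>0$. Thus $y$ is analytic and positive on some interval $(-\varepsilon,\infty)$. By (\ref{psi}), $y=(r/R)\circ\psi$, and therefore $y^3+(y\circ\psi)^3=f\circ\psi$. Also $ay(a)\to b$. Lemma \ref{sym} now yields (\ref{symm}).

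Let $(-s_0,s_0)$, $0<s_0\le1$, be the largest subinterval of $(-1,1)$ about $0$ on which $\psi(is)\in\bbh$. Continuing (\ref{symm}) analytically, we obtain
\begin{equation}\label{blow}
2\Re y(is)^3=(1-s^2)^{-3/2},\qquad|s|<s_0.
\end{equation}
By continuity, $|\arg y(is)|\le\pi/6$ for $|s|\le s_0$. Hence $\psi(\pm is_0)\in\bbh$, and the maximality of the interval forces $s_0=1$. But then (\ref{blow}) contradicts the boundedness of $y$ on $[-i,i]$.
\end{proof}

\begin{corollary}\label{five}
Let $2\le n\le5$ and $1\le k\le n-1$. No convex body in $\bbr^n$ has two $k$-equisectional points.
\end{corollary}
\begin{proof}
If $k=1$, a planar section through both points would be a convex body with two equichordal points, which is impossible by \cite{Ry}. The other cases are contained in Theorems \ref{main2} and \ref{main3}.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{proofkey}

Suppose that such a point $a_0$ exists. We shall see that the polygon with the vertices $a_{j+1}=\psi(a_j)$ turns sharply in one direction at $a_1$ and turns back at $a_2$, and that the Schwarz lemma forbids this.

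Dividing $r,\rho,\ell$ by $c^{1/3}$, we may assume that $c=1$. Write $r_j=r(a_j)$, $\rho_j=\rho(a_j)$, and
\[d_j=a_{j+1}-a_j=\ell R(a_j)/\rho_j.\]
Since $\Re\rho_0\ge0$ and $\tau\rho_0^3\ge1$, the number $\rho_0$ is real, $\rho_0\ge\tau^{-1/3}$, and $a_0\ne\pm i$. So $d_0>0$. Hence $a_j\in\bbh$ for $j\ge1$, and $d_j=D(a_{j+1})$ for $j\ge0$. Put
\[\kappa=\frac{d_0}{d_1}=\frac{\rho_1}{r_1}=xe^{-i\varphi},\qquad\nu=\frac{d_2}{d_1}=\frac{r_2}{\rho_2}=\sigma e^{-i\omega},\qquad x,\sigma>0.\]
Replacing $a_0$ by $\bar a_0$ if necessary, we assume that $0\le\varphi<\pi/2$.

Recall the Schwarz--Pick inequality for a holomorphic map $h:\bbh\to\bbh$:
\begin{equation}\label{pick}
\frac{|h(w)-h(w')|^2}{\Re h(w)\,\Re h(w')}\le\frac{|w-w'|^2}{\Re w\,\Re w'}.
\end{equation}
Applied to $D$ at $a_2,a_3$, it gives $|1-1/\nu|<1$. So we may take $|\omega|<\pi/2$.

The function $\tilde D(w)=D(a_0+d_0w)/d_0$ maps $\bbh$ into itself, fixes $1$, and is not the identity. As in Richards' theorem \cite{Ri}, consider
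\[p(w)=\frac{(w-1)(\tilde D(w)+1)}{w-\tilde D(w)},\qquad\text{so that}\quad1-\frac2{p(w)}=\frac{\tilde D(w)-1}{\tilde D(w)+1}\cdot\frac{w+1}{w-1}.\]
By the Schwarz lemma, $\Re p\ge1$ on $\bbh$. At the points $w_2=1+1/\kappa$ and $w_3=w_2+\nu/\kappa$, which correspond to $a_2$ and $a_3$, we have
\begin{equation}\label{p23}
p(w_2)=\frac{1+1/\kappa}{\kappa},\qquad p(w_3)=\frac{(1+\nu)(1+\nu/\kappa)}{\kappa\,(1+1/\kappa)}.
\end{equation}

STEP I. {\it The first turn.} The inequality $\Re p(w_2)\ge1$ reads
\begin{equation}\label{P1}
x^2\le x\cos\varphi+\cos2\varphi.
\end{equation}
It requires $\cos^2\varphi+4\cos2\varphi\ge0$, whence $\varphi<49\dg$.

Put $E=r_1^2$ and $\eta=\arg E$. Since $r_1=y(a_0)R(a_1)$, we have $E=\rho_0^2+\ell^2+2\ell a_0y(a_0)$, and the last term is purely imaginary. Thus $\Re E\ge\tau^{-2/3}+\ell^2$, and $|\eta|<90\dg$. The equation $r_1^3+\tau\rho_1^3=1$ gives
\begin{equation}\label{mu}
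1+\tau\kappa^3=\mu e^{-3i\eta/2},\qquad\mu=|E|^{-3/2}<\tau\cos^{3/2}\eta.
\end{equation}
In particular, $\Re\kappa^3<0$. Hence $30\dg<\varphi<49\dg$ and $\eta>0$. By estimating distances to rays in (\ref{mu}), we obtain
\begin{equation}\label{tri}
\sin3\varphi\le\mu,\qquad x^3\ge\sin\min\{3\eta/2,\,90\dg\},\qquad x^3\ge1-\mu.
\end{equation}

We have $x<1$. Otherwise (\ref{P1}) gives $\cos\varphi+\cos2\varphi\ge1$, so that $\varphi<40\dg$ and $\cos3\varphi>-1/2$. Then $(\mu/\tau)^2>\tau^{-2}-\tau^{-1}x^3+x^6\ge1$, contrary to (\ref{mu}).

We also have $\eta<30\dg$. Otherwise (\ref{mu}) and (\ref{tri}) give $\sin3\varphi<0.807$, hence $\varphi>42\dg$, and also $x>0.89$. This is incompatible with (\ref{P1}), which would give $x^2<0.744x+0.105$.

Now $\sin3\varphi\le\cos\eta$ yields $3\varphi\ge90\dg+\eta$. Also $\sin\eta\le2^{-1/2}\sin(3\eta/2)$, because $\eta<30\dg$. Therefore
\begin{equation}\label{ang}
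50\dg\le2\varphi-\eta\le98\dg,\qquad\frac{\sin\eta}{x}\le\min\Big\{\frac1{2x},\,\frac{x^2}{\sqrt2}\Big\}\le2^{-5/6}<0.562.
\end{equation}

STEP II. {\it The second turn.} We have $r_2^2=\rho_1^2+\ell^2+2\ell a_1y(a_1)$ and $a_1y(a_1)=\kappa\,(a_0y(a_0)+\ell)$. Hence
\[r_2^2=\kappa^2E+i\kappa\Im E+\ell^2(1+2\kappa),\]
and
\begin{align*}
\frac{\Im(e^{\pi i/12}r_2^2)}{x^2|E|}={}&-\sin(2\varphi-\eta-15\dg)+\frac{\sin\eta}x\cos(\varphi-15\dg)\\
&+\frac{\ell^2}{x^2|E|}\big(\sin15\dg-2x\sin(\varphi-15\dg)\big).
\end{align*}
By (\ref{ang}), the first term is less than $-0.573$. If $x\ge1/2$, the second term is less than $0.562$ and the third is negative. If $x<1/2$, the second term is less than $0.18$ and the third is less than $0.13$, since $\ell^2/|E|\le1-\mu^{2/3}\le1-\mu\le x^3$. In both cases the sum is negative.

Because $|\arg r_2|\le\pi/3$, it follows that $1+\tau\nu^{-3}=r_2^{-3}$ has argument in $(\pi/8,\pi]$. Consequently, $3\omega\in(\pi/8,\pi]$ modulo $2\pi$, and
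\[\sigma^3\sin(\pi/8)\le\sin(3\omega-\pi/8).\]
We know that $|\omega|<\pi/2$, while $\Re d_2>0$ gives $\omega>\varphi-\pi/2>-\pi/3$. Thus $\pi/24<\omega\le\pi/3$, and
\[\sigma<1.38,\qquad\omega\ge\pi/24+0.1275\,\sigma^3.\]
In particular, $\omega\ge\omega_0$, where
\[\omega_0=\begin{cases}0.24\,\sigma,&\sigma\le1,\\ 0.25+0.38\,(\sigma-1),&\sigma>1.\end{cases}\]
Note that $\omega_0<0.4<\varphi$.

STEP III. {\it An upper bound.} Denote
\[\Delta=\arg p(w_2)-\arg p(w_3),\qquad q=\frac1{1+x}\in\Big(\frac12,1\Big),\qquad s=\sigma q.\]
Since $x<1$, we have $\arg p(w_2)\ge3\varphi/2$. Since $0<\omega<2\varphi$, we have $\cos(\varphi-\omega)\ge\cos\varphi$. We apply (\ref{pick}) to $p$ at $w_2,w_3$ and obtain
\[4\sin^2\frac\Delta2\le\frac{|w_3-w_2|^2}{\Re w_2\,\Re w_3}\,\cos\frac{3\varphi}2\le\frac{s^2}{1+s}\cdot\frac{\cos(3\varphi/2)}{\cos^2\varphi}\le\frac{0.943\,s^2}{1+s}.\]
In the last step we used that $\cos(3\varphi/2)/\cos^2\varphi$ decreases on $[30\dg,49\dg]$. Since $s<1.38$, this gives $|\sin(\Delta/2)|\le0.435$, and then $|\Delta|\le1.006\,s/\sqrt{1+s}$. The right side is concave in $s$. Its tangent at $s=1/2$ yields
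\begin{equation}\label{up}
\Delta\le0.07+0.69\,\sigma q.
\end{equation}

STEP IV. {\it A lower bound.} For $t>0$ and $|\theta|<\pi/2$, let
\[\Theta(t,\theta)=\arg(1+te^{i\theta})=\frac\theta2+\arctan\Big(\frac{t-1}{t+1}\tan\frac\theta2\Big).\]
This function increases in $\theta$. For $\theta\ge0$, the difference $\Theta(t,\theta)-\theta t/(1+t)$ has the sign of $t-1$, and its modulus is at most $\tan(\theta/2)-\theta/2$. The latter is less than $0.003$ for $\theta\le0.4$, and less than $0.029$ for $\theta\le49\dg$. By (\ref{p23}),
\begin{align*}
\Delta&=2\Theta(1/x,\varphi)+\Theta(\sigma,\omega)-\Theta(\sigma/x,\varphi-\omega)\\
&\ge2q\varphi+\frac{\sigma\omega_0}{1+\sigma}-\frac{\sigma}{\sigma+x}\,(\varphi-\omega_0)-0.035.
\end{align*}

If $\sigma\le1$, then $\sigma/(\sigma+x)\le q$. Using $\varphi>0.5235$, we get
\begin{align*}
\Delta-(0.07+0.69\,\sigma q)&\ge q\,(0.5235-0.45\,\sigma)+0.12\,\sigma^2-0.105\\
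&\ge0.156-0.225\,\sigma+0.12\,\sigma^2>0.
\end{align*}

If $\sigma=1+\delta$ with $0<\delta<0.38$, then $\sigma/(\sigma+x)\le q+\delta/4$. Hence
\[\Delta\ge\varphi\,(q-\delta/4)+\omega_0\,(q+1/2+\delta/4)-0.035,\]
and
\[\Delta-(0.07+0.69\,\sigma q)\ge0.02+0.083\,q+\delta\,(0.12-0.31\,q).\]
The right side is affine in each variable and positive at the four vertices of the rectangle $1/2\le q\le1$, $0\le\delta\le0.38$. So it is positive throughout.

In both cases we have a contradiction with (\ref{up}), and the lemma is proved.\qed

\end{document}
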